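\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\newtheorem{setup}[defn]{Setup}
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\medim}{medim}
\DeclareMathOperator{\mevol}{mevol}
\DeclareMathOperator{\lognorm}{lognorm}
\DeclareMathOperator{\tors}{tors}
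\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Cheap embeddings from quadratic extensions]
{Cheap embeddings from quadratic extensions:\\ Homology growth below the real rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the dynamical upper bounds for homology growth to arbitrary Farber
sequences and show that, for $S$-arithmetic groups, they vanish below the rank
over a suitable quadratic extension. Consequently, every lattice, cocompact or
not, in a higher rank simple Lie group of type $B$, $C$, $E_7$, $E_8$, $F_4$,
or~$G_2$ has vanishing Betti number growth over every field and vanishing
logarithmic torsion growth in all degrees below the real rank.
\end{abstract}

\maketitle

\section{Introduction}

We prove vanishing results for mod~$p$ homology growth and torsion homology growth
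that apply to cocompact lattices in higher degrees. They rest on two observations:
\begin{enumerate}[label=(\arabic*)]
\item Homology growth is controlled by ordinary group homology with coefficients in
  modules on which $1-t$ is invertible for every element~$t$ of infinite order.
\item An anisotropic group has an empty rational Tits building, but it acts on the
  building over a quadratic extension. For suitable extensions, all stabilisers of
  this action are acyclic with such coefficients.
\end{enumerate}

Li, L\"oh, Moraschini, Sauer, and Uschold bounded homology growth by two invariants
of the profinite completion~\cite[Theorem~1.2]{CEP}. Their motivation is the
conjecture that, for irreducible lattices in a semisimple Lie group of real
rank~$r\ge2$, mod~$p$ Betti numbers and logarithmic torsion grow sublinearly in the
covolume in all degrees~$n<r$~\cite[Conjecture~1.15]{CEP}.

Two cases of this conjecture were known. Ab\'ert, Bergeron, Fr\k{a}czyk, and
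Gaboriau treated the finite index subgroups of a fixed arithmetic lattice in degrees
below the $\Q$-rank~\cite{ABFG}; for cocompact lattices this range is empty. In
degree~$1$, after work of Ab\'ert, Gelander, and Nikolov~\cite{AGN},
Benjamini--Schramm convergent sequences of torsion-free lattices were treated by
Fr\k{a}czyk, Mellick, and Wilkens for Betti numbers~\cite{FMW} and by Slutsky for
torsion~\cite{Slu}. See~\cite{BS25} for a survey of vanishing below the rank.

We first generalise the upper bounds and then show that they are zero in a range
which, for most types of simple Lie groups, is the conjectured one.

\subsection{Setup}

Let $\Gamma$ be a group of type~$\FP_{n+1}$ and let $Z$ be $\Z$ or a finite field.
A \emph{standard action} $\alpha\colon\Gamma\curvearrowright(X,\mu)$ is an
essentially free measure preserving action on a standard Borel probability space.
Its measured embedding dimension~$\medim_n^Z(\alpha)$ and measured embedding
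volume~$\mevol_n(\alpha)$ are recalled in Section~\ref{sec:basic}. For a non-empty
finite $\Gamma$-set~$Y$ and a field~$F$, we put
\[
 b_n(Y;F)=\frac{\dim_F H_n(\Gamma;F[Y])}{\#Y},
 \qquad
 t_n(Y)=\frac{\log\#\tors H_n(\Gamma;\Z[Y])}{\#Y}.
\]
By the Shapiro lemma, for $Y=\Gamma/\Lambda$ the homology groups in question are
those of the subgroup~$\Lambda$. A sequence~$(Y_i)$ is \emph{Farber} if the
proportion of points fixed by any given $\gamma\in\Gamma\setminus\{1\}$ tends to
zero.

\begin{defn}\label{def:approx}
A net $(Y_i)$ of non-empty finite $\Gamma$-sets \emph{approximates}~$\alpha$ if for
every measurable map $c\colon X\to P$ to a finite set there are maps
$c_i\colon Y_i\to P$ such that the law of $(c_i(\gamma y))_{\gamma\in\Gamma}$, for
uniformly distributed~$y\in Y_i$, converges weakly to the law of
$(c(\gamma x))_{\gamma\in\Gamma}$.
\end{defn}

\subsection{Upper bounds for gradient invariants}

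\begin{thm}[dynamical upper bounds; Section~\ref{sec:upper}]\label{thm:upper}
Let $\Gamma$ be of type~$\FP_{n+1}$ and let $(Y_i)$ approximate the standard
action~$\alpha$. Then, for every field~$F$ that is a $Z$-algebra,
\[
 \limsup_i b_n(Y_i;F)\le\medim_n^Z(\alpha)
 \qquad\text{and}\qquad
 \limsup_i t_n(Y_i)\le\mevol_n(\alpha).
\]
\end{thm}

The quotients by a directed system of finite index normal subgroups with trivial
intersection approximate the associated profinite action, and this case
is~\cite[Theorem~1.2]{CEP}. Neither normality nor nesting is needed here: every
Farber sequence of an infinite group approximates the Bernoulli shift
(Example~\ref{ex:approx}). For rank gradients and cost, the corresponding extension
was obtained by Ab\'ert and T\'oth~\cite{AT}.

\subsection{Vanishing for arithmetic groups}\label{subsec:arith}

Let $k$ be a number field, let $S$ be a finite set of places containing the
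archimedean ones, and let $\bG$ be a connected semisimple $k$-group. We call a group
\emph{$S$-arithmetic of type~$\bG$} if some finite index subgroup has a homomorphism
to~$\bG(k)$ with finite kernel whose image is commensurable with~$\bG(\cO_S)$. Such
groups are of type~$\FP_\infty$~\cite{BoS}.

\begin{defn}[quadratic rank]
A quadratic field extension~$L/k$ is \emph{admissible} if some place in~$S$ splits
in~$L$; complex places count as split. The algebra $L=k\times k$ is
\emph{admissible} if $\#S\ge2$, and we set $\rk_{k\times k}\bG=2\rk_k\bG$. The
\emph{quadratic rank} is
\[
 \rho(\bG,S)=\max\{\rk_L\bG \mid L\text{ admissible}\}.
\]
\end{defn}

For a non-empty finite subset $\Sigma\subset\Gamma$, let
$\omega_\Sigma(Y)=\max_{t\in\Sigma}\#(\langle t\rangle\backslash Y)/\#Y$. If
$\Sigma$ consists of elements of infinite order, then $\omega_\Sigma(Y_i)\to0$ along
every Farber sequence.

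\begin{thm}[vanishing below the quadratic rank; Section~\ref{sec:building}]
\label{thm:arith}
Let $\Gamma$ be $S$-arithmetic of type~$\bG$ and let $n<\rho(\bG,S)$.
\begin{enumerate}
\item Every standard $\Gamma$-action~$\alpha$ satisfies
  $\medim_n^Z(\alpha)=0$ and $\mevol_n(\alpha)=0$.
\item There are $\kappa>0$ and a finite set $\Sigma\subset\Gamma$ of elements of
  infinite order such that, for all non-empty finite $\Gamma$-sets~$Y$ and all
  fields~$F$,
  \[
   b_n(Y;F)\le\kappa\,\omega_\Sigma(Y),
   \qquad
   t_n(Y)\le\kappa\,\omega_\Sigma(Y)\log\frac{2}{\omega_\Sigma(Y)}.
  \]
\end{enumerate}
In particular, $b_n(\,\cdot\,;F)$ and $t_n$ tend to zero along every Farber sequence.
\end{thm}

We always have $\rho(\bG,S)\ge\rk_k\bG$, so this contains the vanishing below the
$\Q$-rank from~\cite{ABFG}. However, $\rho(\bG,S)$ is often much larger.

\subsection{Lattices}

\begin{thm}[simple Lie groups; Section~\ref{sec:lattices}]\label{thm:real}
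Let $G$ be a connected simple Lie group with finite centre and real rank~$r\ge2$.
Suppose that its Lie algebra is
\begin{itemize}
\item a real or complex simple Lie algebra of type $B_\ell$, $C_\ell$, $E_7$, $E_8$,
  $F_4$, or~$G_2$, or
\item $\mathfrak{so}(p,q)$ with $p\ge q+4$ and $p+q\ge10$.
\end{itemize}
Let $\Gamma$ be any lattice in~$G$ and let $(\Gamma_i)$ be any sequence of finite
index subgroups with $[\Gamma:\Gamma_i]\to\infty$. Then, for all $n\le r-1$ and all
fields~$F$,
\[
 \lim_{i\to\infty}\frac{\dim_F H_n(\Gamma_i;F)}{[\Gamma:\Gamma_i]}=0
 \qquad\text{and}\qquad
 \lim_{i\to\infty}\frac{\log\#\tors H_n(\Gamma_i;\Z)}{[\Gamma:\Gamma_i]}=0.
\]
For the other simple Lie algebras of type~$D_\ell$ with $\ell\ge5$, this holds for
$n\le r-3$.
\end{thm}

For the groups in the two items, this proves the second assertion
of~\cite[Conjecture~1.15]{CEP}, and also the first one for sequences contained in a
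common lattice. The full range $n\le r-1$ also holds for the lattices in $\SL_d(\R)$
and $\mathrm{SU}(p,q)$ that are defined by hermitian forms over fields
(Proposition~\ref{prop:rank}). We know of no earlier result of this kind for
cocompact lattices in simple Lie groups in any degree~$n\ge2$.

For $p$-adic groups, we obtain a computation in all degrees.

\begin{thm}[$p$-adic groups; Section~\ref{sec:lattices}]\label{thm:padic}
Let $K$ be a finite extension of~$\Q_p$ and let $\bH$ be an absolutely almost simple
$K$-group of type $B_\ell$, $C_\ell$, $E_7$, $E_8$, $F_4$, or~$G_2$ and of
$K$-rank~$r\ge2$. Let $\Gamma<\bH(K)$ be a torsion-free lattice and let $(Y_i)$ be a
Farber sequence. Then, for all $n\in\N$ and all fields~$F$,
\[
 \lim_{i\to\infty}b_n(Y_i;F)=
 \begin{cases}(-1)^r\chi(\Gamma)&\text{if }n=r\\ 0&\text{otherwise}\end{cases}
 \qquad\text{and}\qquad
 \lim_{i\to\infty}t_n(Y_i)=0.
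\]
\end{thm}

\begin{rem}[relation with earlier methods]
Deducing vanishing from an action on a highly connected complex whose stabilisers
have free abelian normal subgroups is the strategy of~\cite{ABFG}; an algebraic
version is developed in~\cite{ACRP}. Their bootstrapping theorems are stated for
actions with finitely many orbits of cells in low dimensions, which fails for our
actions. Observation~(1), implemented by a universal localisation in the sense of
Cohn~\cite{Cohn}, removes all finiteness conditions on the action and its
stabilisers. Observation~(2) has several relatives: the cocompact lattices with many
commuting elements in~\cite{AGN}, the geometries of flags opposite to their image
under an involution in Phan theory~\cite{BGHS}, and the use of opposite parabolic
subgroups for unitary cohomology by Bader and Sauer~\cite{BS23}.
\end{rem}

\subsection{Open problems}

We do not prove the whole of~\cite[Conjecture~1.15]{CEP}. First, our constants depend
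on the ambient lattice, so sequences of unrelated lattices remain open in
degrees~$\ge2$. Second, the quadratic rank can be smaller than the real rank in types
$A_\ell$, $D_\ell$, and~$E_6$, and for groups with several simple factors. For
example, it is~$0$ for the norm one group of a division algebra of odd prime degree,
and it is~$1$ for irreducible cocompact lattices in~$\SL_2(\R)^3$. For such lattices
our method gives no information in degree~$2$.

\section{Basic notions}\label{sec:basic}

We fix conventions and recall the invariants from~\cite{CEP}.

\begin{setup}\label{setup:main}
Let $n\in\N$ and let $\Gamma$ be of type~$\FP_{n+1}$. Matrices act on row vectors
from the right; thus $fg$ means ``first~$f$, then~$g$''. We fix a free
resolution~$C_*$ of the trivial left $\Z\Gamma$-module~$\Z$ with
$C_j=(\Z\Gamma)^{d_j}$ for $j\le n+1$ and boundary matrices~$A_j$. We put $A_0=0$,
and chain homotopies are zero in degree~$-1$. For a right $\Z\Gamma$-module~$M$, the
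groups $H_j(\Gamma;M)$ with $j\le n$ are computed by the complex~$(M^{d_j},A_j)$. If
$Y$ is a $\Gamma$-set, then $Z[Y]$ is a right module via $y\cdot\gamma=\gamma^{-1}y$.
\end{setup}

\subsection{Measured embeddings}

Let $\alpha\colon\Gamma\curvearrowright(X,\mu)$ be a standard action. The ring
$R=L^\infty(\alpha,Z)*\Gamma$ consists of the finite sums
$\sum_\gamma\lambda_\gamma\gamma$, where the $\lambda_\gamma\colon X\to Z$ are
measurable with finitely many values, and
$\gamma\lambda=\lambda(\gamma^{-1}\,\cdot\,)\gamma$. We use the usual absolute value
on~$\Z$ and the trivial one on finite fields.

A \emph{marked projective module} is a module~$R^e\Pi$, where $\Pi$ is a diagonal
matrix of characteristic functions $\chi_{B_1},\dots,\chi_{B_e}$. Its dimension is
$\sum_s\mu(B_s)$. Subsets and finite partitions of the~$B_s$ define \emph{marked
summands} and \emph{marked decompositions}. A homomorphism $R^e\Pi\to R^{e'}\Pi'$ is
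a matrix $f=\Pi f\Pi'$, say with entries $\sum_\gamma\lambda_{s,j,\gamma}\gamma$. Its
$\ell^1$-operator norm is~\cite[Section~2.7]{CEP}
\begin{equation}\label{eq:norm}
 \|f\|=\max_s\ \esssup_{x\in X}\ \sum_{j,\gamma}|\lambda_{s,j,\gamma}(x)|.
\end{equation}
For $f\colon M\to N$, one defines
\[
 \lognorm(f)=\inf\sum_l\min\{\dim M_l,\dim N_l\}\cdot\log_+\|f|_{M_l}\|,
\]
where the infimum runs over all marked decompositions $M=\bigoplus_lM_l$ and all
marked summands $N_l\subset N$ containing the image of~$M_l$.

The complex
$R\otimes_{\Z\Gamma}C_*\cong L^\infty(\alpha,Z)\otimes_\Z C_*$ is a free
$R$-resolution of~$L^\infty(\alpha,Z)$, because $C_*\to\Z$ is a homotopy equivalence
over~$\Z$. An \emph{$\alpha$-embedding} consists of a complex~$D_*$ of marked
projective modules with a surjective augmentation to~$L^\infty(\alpha,Z)$ and an
$R$-chain map $R\otimes_{\Z\Gamma}C_*\to D_*$ up to degree~$n+1$ that extends the
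identity. Taking infima over all $\alpha$-embeddings, one sets
\[
 \medim_n^Z(\alpha)=\inf\dim D_n,
 \qquad
 \mevol_n(\alpha)=\inf\lognorm(\partial^D_{n+1})\quad(\text{for }Z=\Z).
\]

\subsection{The torsion estimate}

The norm of a map between based free modules is the maximal $\ell^1$-norm of a row.
The following estimate is a version of Gabber's lemma~\cite{Sou}.

\begin{lem}\label{lem:gabber}
Let $N\subset\Z^e$ be a subgroup and let $v_1,\dots,v_m\in N$ be a basis
of~$\Q\otimes N$. Then $\#\tors(\Z^e/N)\le\prod_s\|v_s\|_1$.
\end{lem}
\begin{proof}
Let $\overline N=\Z^e\cap(\Q\otimes N)$. The torsion subgroup is $\overline N/N$. Its
order is at most the index of $\langle v_1,\dots,v_m\rangle$ in~$\overline N$, which
is the greatest common divisor of the $m\times m$-minors of the matrix with
rows~$v_s$. Each minor has absolute value at most $\prod_s\|v_s\|_1$.
\end{proof}

\section{Proof of the dynamical upper bounds}\label{sec:upper}

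As in~\cite{CEP}, we use that an embedding has a homotopy retraction. We transfer the
retraction to the sets~$Y_i$ and absorb the resulting errors into a cokernel, so that
no strictification of complexes is needed.

\begin{ex}\label{ex:approx}
Let $(\Gamma_i)$ be a directed system of finite index subgroups such that the action
on $\varprojlim\Gamma/\Gamma_i$ is essentially free. Then $(\Gamma/\Gamma_i)$
approximates this action, because every~$c$ is a limit in measure of maps that factor
through the~$\Gamma/\Gamma_i$.

Let $\Gamma$ be infinite and let $(Y_i)$ be Farber. Then $(Y_i)$ approximates the
Bernoulli shift on~$[0,1]^\Gamma$, by the following standard argument. By a diagonal
argument, we may assume that $c$ depends on finitely many coordinates. Label the
points of~$Y_i$ independently and uniformly in~$[0,1]$, and define $c_i$ by the same
local rule as~$c$. By the Farber condition, the expected frequency of every finite
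pattern converges to its probability under~$\mu$. Its variance is $O(1/\#Y_i)$, and
$\#Y_i\to\infty$. Hence suitable labellings exist.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $f_*\colon R\otimes C_*\to D_*$ be an $\alpha$-embedding. Write $A=A_{n+1}$ and
$B=\partial^D_{n+1}$. Since $D_*$ is projective and $R\otimes C_*$ is a resolution,
there are a chain map $g_*\colon D_*\to R\otimes C_*$ and a homotopy~$h_*$ with
\begin{equation}\label{eq:retract}
 Af_n=f_{n+1}B,\qquad Bg_n=g_{n+1}A,\qquad 1=f_ng_n+h_nA+A_nh_{n-1}.
\end{equation}
Fix a marked decomposition $D_{n+1}=\bigoplus_lM_l$ and marked summands
$N_l\subset D_n$ with $M_lB\subset N_l$.

\emph{Transfer to~$Y_i$.}
Only finitely many functions on~$X$ occur in these matrices and in the idempotents
that define $D_n$, $D_{n+1}$, $M_l$, and~$N_l$. Let $c\colon X\to P$ be the finite
partition that they generate, with null atoms discarded, and choose $c_i$ as in
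Definition~\ref{def:approx}. We let an element
$\sum_\gamma(\ell_\gamma\circ c)\gamma$ act on~$Z[Y_i]$ by
\[
 y\longmapsto\sum_\gamma\ell_\gamma(c_i(y))\,\gamma^{-1}y.
\]
On~$Z\Gamma$ this is the usual action. The diagonal idempotents become coordinate
projections and define based free modules $D^i_n$, $D^i_{n+1}$, $M_l^i$,~$N_l^i$.
Their ranks divided by~$\#Y_i$ converge to the dimensions of the original modules.
Let $C_j^i=Z[Y_i]^{d_j}$. Composing with the coordinate projections where necessary,
we obtain maps between these modules, which we denote by the same letters as before.
Their norms are bounded independently of~$i$.

Call a net of maps \emph{negligible} if it is bounded in norm and has only
$o(\#Y_i)$ non-zero rows. Every polynomial expression in our matrices that vanishes
over~$R$ gives a negligible net. Indeed, its coefficients at~$x\in X$ and
at~$y\in Y_i$ are given by the same functions of the patterns $(c(\gamma x))_\gamma$
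and $(c_i(\gamma y))_\gamma$, where $\gamma$ runs over a fixed finite set. These
functions vanish on all patterns of positive measure, and the other patterns occur
for only $o(\#Y_i)$ points~$y$.

\emph{Betti numbers.}
By~\eqref{eq:retract}, the endomorphism $\varepsilon=1-f_ng_n-h_nA-A_nh_{n-1}$
of~$C_n^i$ is negligible. Define
\[
 \Phi=(f_n,\varepsilon)\colon C_n^i\to D_n^i\oplus C_n^i,
 \qquad
 \Psi\colon D_n^i\oplus C_n^i\to C_n^i,\quad (u,v)\mapsto ug_n+v.
\]
Then $\Phi\Psi=1-h_nA-A_nh_{n-1}$ holds exactly. Thus every cycle in the kernel
of~$\Phi$ is a boundary, also after tensoring with~$F$. It follows that
\[
 \dim_FH_n(\Gamma;F[Y_i])\le\rk D_n^i+o(\#Y_i).
\]
Dividing by~$\#Y_i$ and taking the infimum over all embeddings gives the first bound.

\emph{Torsion.}
Let $Z=\Z$. Consider the maps
\[
 B'=(B,\ g_{n+1}A-Bg_n)\quad\text{on }D^i_{n+1},
 \qquad
 B''=A\Phi-f_{n+1}B'\quad\text{on }C^i_{n+1},
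\]
and the subgroup $N=\im B'+\im B''$ of $D_n^i\oplus C_n^i$. We have
\[
 A\Phi=B''+f_{n+1}B',\qquad
 B'\Psi=g_{n+1}A,\qquad
 B''\Psi=(1-Ah_n-f_{n+1}g_{n+1})A.
\]
Hence $\Phi$ maps $\im A$ into~$N$, and $\Psi$ maps $N$ into~$\im A$. The induced
endomorphism $\Phi\Psi$ of $C_n^i/\im A$ is the identity on $H_n(\Gamma;\Z[Y_i])$.
Therefore this homology group embeds into $(D_n^i\oplus C_n^i)/N$.

By~\eqref{eq:retract}, both $B''$ and the second component of~$B'$ are negligible. So
is the part of $B|_{M_l^i}$ that lands outside~$N_l^i$. Consequently, $N$ is generated
by $o(\#Y_i)$ vectors of bounded norm together with vectors $(yB,0)$, where $y$ is a
basis vector of some~$M_l^i$ and $yB\in N_l^i$. By~\eqref{eq:norm}, such a vector has
norm at most $\|B|_{M_l}\|$, computed over~$R$. A basis of~$\Q\otimes N$ chosen among
these generators contains at most $\min\{\rk M_l^i,\rk N_l^i\}$ such vectors for
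each~$l$. Lemma~\ref{lem:gabber} yields
\[
 \limsup_it_n(Y_i)\le\sum_l\min\{\dim M_l,\dim N_l\}\cdot\log_+\|B|_{M_l}\|.
\]
We take the infimum over all $M_l$, $N_l$, and all embeddings.
\end{proof}

\section{Aperiodic modules and cheap embeddings}\label{sec:depth}

We reduce the construction of cheap embeddings to a vanishing statement that involves
no norms and no finiteness conditions.

\begin{defn}[depth]
A right $\Z\Gamma$-module is \emph{aperiodic} if $1-t$ acts bijectively on it for
every $t\in\Gamma$ of infinite order. We define
\[
 \depth\Gamma=\inf\{j\in\N\mid H_j(\Gamma;M)\ne0\text{ for some aperiodic }M\}.
\]
\end{defn}

\begin{thm}\label{thm:depth}
Let $\Gamma$ be of type~$\FP_{n+1}$ with $n<\depth\Gamma$. Then assertions~\textup{(i)}
and~\textup{(ii)} of Theorem~\ref{thm:arith} hold for~$\Gamma$.
\end{thm}

\subsection{A universal homotopy}

For matrices over a normed ring, we use the maximum over all rows of the sum of the
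norms of the entries.

\begin{lem}\label{lem:universal}
In the situation of Setup~\ref{setup:main}, let $n<\depth\Gamma$. Then there are a
non-empty finite set $\Sigma\subset\Gamma$ of elements of infinite order and
$m,\kappa_0\in\N$ with the following property.

Let $R$ be a ring with a submultiplicative norm and let $\Z\Gamma\to R$ be a unital
ring homomorphism with $\|\gamma\|\le1$ for all~$\gamma\in\Gamma$. Let $T\ge2$ be an
integer and let $(p_t)_{t\in\Sigma}$ be idempotents in~$R$ with
\[
 \|p_t\|\le1,\qquad\|1-p_t\|\le1,\qquad\bigl((1-p_t)t\bigr)^T=0.
\]
Then there are a diagonal $m\times m$-matrix~$\Pi$ with diagonal entries among
the~$p_t$ and matrices $h_j$, $a_j=a_j\Pi$, $b_j=\Pi b_j$ over~$R$, for
$0\le j\le n$, such that
\begin{equation}\label{eq:homotopy}
 1-h_jA_{j+1}-A_jh_{j-1}=a_jb_j
 \qquad\text{and}\qquad
 \|A_{n+1}a_n\|\le T^{\kappa_0}.
\end{equation}
\end{lem}

\begin{proof}
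Let $\mathcal F$ be the ring obtained from~$\Z\Gamma$ by freely adjoining one
non-commuting variable~$x_t$ for each element~$t$ of infinite order. Let $J$ be the
two-sided ideal generated by the elements
\[
 u_t=1-(1-t)x_t\qquad\text{and}\qquad v_t=1-x_t(1-t).
\]
The ring $U=\mathcal F/J$ is an aperiodic right $\Z\Gamma$-module. Hence the
complex~$(U^{d_j},A_j)$ of free left $U$-modules is exact in degrees $0,\dots,n$. By
projectivity, it has a contraction in these degrees. Lifting the contraction
to~$\mathcal F$, we obtain matrices $H_0,\dots,H_n$ such that all entries of
$1-H_jA_{j+1}-A_jH_{j-1}$ lie in~$J$.

There are finitely many such entries, and each is a finite sum of terms $awb$ with
$a,b\in\mathcal F$ and $w$ one of the generators of~$J$. List all these terms, with
repetitions, and let $W$ be the diagonal $m\times m$-matrix of their middle factors.
Then there are matrices $P_j,Q_j$ over~$\mathcal F$ with
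\begin{equation}\label{eq:formal}
 1-H_jA_{j+1}-A_jH_{j-1}=P_jWQ_j\qquad(0\le j\le n).
\end{equation}
Let $\Sigma$ be the finite set of those~$t$ for which $x_t$ occurs in one of the
matrices $H_j$, $P_j$, $Q_j$,~$W$. It is non-empty, since otherwise $W$ would be the
empty matrix and \eqref{eq:formal} would imply $H_0(\Gamma;\Z)=0$.

Given $R$, $T$, and the~$p_t$, extend $\Z\Gamma\to R$ to~$\mathcal F$ by
\[
 x_t\longmapsto\sum_{i=0}^{T-1}\bigl((1-p_t)t\bigr)^i
 \quad(t\in\Sigma),
 \qquad x_t\longmapsto0\quad(t\notin\Sigma).
\]
For $t\in\Sigma$, the image of~$x_t$ has norm at most~$T$ and is inverse to
$(1-t)+p_tt$. Thus, in~$R$,
\[
 u_t=p_t\,t\,x_t\qquad\text{and}\qquad v_t=x_t\,p_t\,t.
\]
So $W$ maps to $W'\Pi W''$, where $\Pi$ is as in the statement and $W',W''$ are
diagonal of norm at most~$T$. Let $h_j$ be the image of~$H_j$, and put
$a_j=P_jW'\Pi$ and $b_j=\Pi W''Q_j$. Then \eqref{eq:formal} gives the identity
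in~\eqref{eq:homotopy}. The entries of $A_{n+1}P_n$ are fixed non-commutative
polynomials in the group elements and the~$x_t$. Since $T\ge2$, the norm bound
follows with an exponent that is independent of $R$, $T$, and the~$p_t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:depth}}

Let $\Sigma$, $m$, $\kappa_0$ be as in Lemma~\ref{lem:universal}.

\begin{proof}[Proof of \textup{(i)}]
Let $R=L^\infty(\alpha,Z)*\Gamma$ with the norm~\eqref{eq:norm}, and let $T\ge2$.
Every $t\in\Sigma$ acts aperiodically on~$X$. The Rokhlin lemma provides a tower of
height~$T$ for~$t$ whose complement has measure at most~$1/T$. Let $B_t$ be the union
of its base and this complement. Then $\mu(B_t)\le2/T$ and
$\bigcup_{i<T}t^iB_t=X$. Hence $p_t=\chi_{B_t}$ satisfies
\[
 \bigl((1-p_t)t\bigr)^T=\prod_{i=0}^{T-1}(1-\chi_{t^iB_t})\cdot t^T=0,
\]
and Lemma~\ref{lem:universal} applies. Put $e_j=a_jb_j$ and let $\eta$ be the
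augmentation of $R\otimes C_*$. From~\eqref{eq:homotopy} we get
\begin{equation}\label{eq:chain}
 e_jA_j=A_je_{j-1}\quad(1\le j\le n),\qquad e_0\eta=\eta.
\end{equation}
Let $D_j=R^m\Pi$ for $0\le j\le n$, let $D_{n+1}=R^{d_{n+1}}$, and put $b_{n+1}=1$.
Define
\begin{align*}
 \partial_j^D&=b_jA_ja_{j-1}\quad(1\le j\le n+1), & \eta^D&=b_0\eta,\\
 f_j&=e_j^{\,n-j}a_j\quad(0\le j\le n), & f_{n+1}&=1.
\end{align*}
By~\eqref{eq:chain}, we have
$\partial^D_{j+1}\partial^D_j=b_{j+1}A_{j+1}e_jA_ja_{j-1}=0$ and
$\partial_1^D\eta^D=b_1A_1\eta=0$. So $D_*$ is an augmented complex. Moreover,
$f_{n+1}\partial^D_{n+1}=A_{n+1}f_n$ and, for $1\le j\le n$,
\[
 f_j\partial_j^D=e_j^{\,n-j+1}A_ja_{j-1}=A_jf_{j-1}.
\]
Finally, $f_0\eta^D=e_0^{\,n+1}\eta=\eta$; in particular, $\eta^D$ is surjective. Thus
$f_*$ is an $\alpha$-embedding with
\[
 \dim D_n\le\frac{2m}{T}
 \qquad\text{and}\qquad
 \lognorm(\partial^D_{n+1})\le\frac{2m}{T}\cdot\kappa_0\log T.
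\]
Letting $T\to\infty$ proves the claim.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Let $R$ be the ring of endomorphisms of the abelian group~$\Z[Y]$, acting on the
right. Put $\omega=\omega_\Sigma(Y)\le1$ and $T=\max\{2,\lceil1/\omega\rceil\}$, so
that $1/\omega\le T\le2/\omega$. For $t\in\Sigma$, mark $\lceil\ell/T\rceil$ points in
each $t$-cycle of length~$\ell$ in such a way that any $T$ consecutive points include
a marked one. The number of marked points is at most
$\#Y/T+\omega\#Y\le2\omega\#Y$. The coordinate projections~$p_t$ onto the marked
points satisfy the hypotheses of Lemma~\ref{lem:universal}. We obtain a map
\[
 a_n\colon\Z[Y]^{d_n}\longrightarrow D=\Z[Y]^m\Pi
 \qquad\text{with}\qquad\rk D\le2m\omega\#Y.
\]

The induced map $H_n(\Gamma;\Z[Y])\to D/\im(A_{n+1}a_n)$ is injective. Indeed, let $z$
be a cycle with $za_n=wA_{n+1}a_n$. Then $z'=z-wA_{n+1}$ is a cycle with $z'a_n=0$,
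and \eqref{eq:homotopy} shows that $z'=z'h_nA_{n+1}$ is a boundary. The same argument
works after tensoring with~$F$. Therefore $b_n(Y;F)\le2m\omega$. Applying
Lemma~\ref{lem:gabber} to at most $\rk D$ rows of~$A_{n+1}a_n$, we obtain
$t_n(Y)\le2m\omega\kappa_0\log(2/\omega)$.
\end{proof}

\section{Buildings over quadratic algebras}\label{sec:building}

We show that the depth is at least the quadratic rank.

\begin{setup}\label{setup:building}
Let $k$, $S$, $\bG$ be as in Section~\ref{subsec:arith} and let $L$ be admissible
with $\rho=\rk_L\bG\ge1$. Let $\chi$ be the quadratic character
of~$\mathrm{Gal}(\bar k/k)$ associated with~$L$; it is trivial if $L=k\times k$. Let
$\Delta$ be the Tits building of~$\bG$ over~$L$. For $L=k\times k$, this means the
building of $\bG\times\bG$ over~$k$, with the diagonal action of~$\bG(k)$.
\end{setup}

The action of~$\bG(k)$ on~$\Delta$ preserves types, so stabilisers fix simplices
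pointwise. By the Solomon--Tits theorem~\cite{AB}, the complex~$\Delta$ has
dimension~$\rho-1$ and its reduced homology is concentrated in that degree.

Let $\mathbf T_L$ be the $k$-torus of elements of norm one in~$L$. Its cocharacter
module is~$\Z$ with Galois action~$\chi$. By Dirichlet's unit theorem, the rank of
$\mathbf T_L(\cO_S)$ is the number of places in~$S$ that split in~$L$ if $L$ is a
field, and it is $\#S-1$ otherwise. So admissibility means that
$\mathbf T_L(\cO_S)$ has an element of infinite order.

\subsection{Stabilisers}

\begin{lem}\label{lem:stab}
In the situation of Setup~\ref{setup:building}, the stabiliser in~$\bG(k)$ of a
simplex of~$\Delta$ has the form~$\bH(k)$, where $\bH\le\bG$ is a $k$-subgroup with a
commutative normal $k$-subgroup~$\bA$ such that $\bA(k)\cap\bG(\cO_S)$ contains an
element of infinite order.
\end{lem}

\begin{proof}
If $L$ is a field, a simplex is a proper parabolic $L$-subgroup~$P$, and we let $Q$ be
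its Galois conjugate. If $L=k\times k$, a simplex is a pair $(P,Q)\ne(\bG,\bG)$ of
parabolic $k$-subgroups. In both cases, $\sigma\in\mathrm{Gal}(\bar k/k)$ fixes $P$
and~$Q$ if $\chi(\sigma)=1$ and exchanges them otherwise. Thus $\bH=P\cap Q$ is
defined over~$k$. As parabolic subgroups are self-normalising, the stabiliser of the
simplex in~$\bG(k)$ is~$\bH(k)$. The group~$\bH$ is connected and contains a maximal
torus of~$\bG$~\cite[Proposition~14.22]{Bor}.

Suppose first that the unipotent radical of~$\bH$ is non-trivial. Its centre~$\bA$ is
a non-trivial vector group, defined over~$k$ and normal in~$\bH$. Every non-trivial
element of~$\bA(k)$ is unipotent, so it has infinite order and a positive power
in~$\bG(\cO_S)$.

Now suppose that $\bH$ is reductive. Over~$\bar k$, choose a maximal torus of~$\bH$
and let $\Phi_P$, $\Phi_Q$ be the sets of roots of $P$ and~$Q$. Each of these sets
contains $\beta$ or~$-\beta$ for every root~$\beta$ of~$\bG$. Their intersection is
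the root system of~$\bH$ and thus is symmetric. Let $\beta\in\Phi_P$. If
$-\beta\notin\Phi_Q$, then $\beta\in\Phi_P\cap\Phi_Q$, and symmetry gives the
contradiction $-\beta\in\Phi_Q$. Hence $-\Phi_P\subset\Phi_Q$. Exchanging $P$ and~$Q$,
we conclude that $\Phi_Q=-\Phi_P$. In particular, $P$ and~$Q$ are opposite and both
proper.

Consider the cocharacter
\[
 \lambda=\sum_{\beta\in\Phi_P\setminus\Phi_Q}\beta^\vee.
\]
It is a non-empty sum of coroots that are positive for any Borel subgroup of~$P$
containing the torus, so $\lambda\ne0$. It is invariant under the Weyl group of~$\bH$
and therefore takes values in the centre of~$\bH$. Since all maximal tori of~$\bH$ are
conjugate in~$\bH$, it depends only on the ordered pair~$(P,Q)$. Exchanging $P$
and~$Q$ replaces $\lambda$ by~$-\lambda$. It follows that
$\sigma\lambda=\chi(\sigma)\lambda$ for all~$\sigma\in\mathrm{Gal}(\bar k/k)$.

Hence $\lambda$ descends to a $k$-homomorphism $\mathbf T_L\to\bH$ with finite kernel
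and central image~$\bA$. Like every $k$-homomorphism, it maps a finite index subgroup
of~$\mathbf T_L(\cO_S)$ into~$\bG(\cO_S)$. This subgroup has an element of infinite
order because $L$ is admissible.
\end{proof}

\subsection{Depth of arithmetic groups}

\begin{thm}\label{thm:building}
If $\Gamma$ is $S$-arithmetic of type~$\bG$, then $\depth\Gamma\ge\rho(\bG,S)$.
\end{thm}

\begin{proof}
Let $L$, $\rho$, $\Delta$ be as in Setup~\ref{setup:building} and let $M$ be an
aperiodic module. We show that $H_j(\Gamma;M)=0$ for $j<\rho$. By the
Lyndon--Hochschild--Serre spectral sequence, it suffices to do this for a normal
subgroup of finite index. So we may assume that there is a homomorphism
$\pi\colon\Gamma\to\bG(k)$ with finite kernel~$E$ and image commensurable
with~$\bG(\cO_S)$.

Let $\tau$ be a simplex of~$\Delta$ and let $\bA$ be as in Lemma~\ref{lem:stab}. The
group $N=\pi^{-1}(\bA(k))$ is normal in the stabiliser~$\Gamma_\tau$, satisfies
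$[N,N]\subset E$, and contains an element of infinite order. Let $s$ be a positive
power of this element that centralises~$E$. For $g\in N$ we have $gsg^{-1}=se$ with
$e\in E$, so $t=s^{\#E}$ is central in~$N$. Since $1-t$ acts bijectively on~$M$, we
have $H_*(\langle t\rangle;M)=0$. Two applications of the spectral sequence, for
$\langle t\rangle\lhd N\lhd\Gamma_\tau$, give $H_*(\Gamma_\tau;M)=0$.

Each simplicial chain module~$C_q(\Delta)$ is a direct sum of permutation modules
$\Z[\Gamma/\Gamma_\tau]$. By the Shapiro lemma,
$H_*(\Gamma;M\otimes_\Z C_q(\Delta))=0$ for all~$q\ge0$. The Solomon--Tits theorem
gives an exact sequence of $\Z$-free modules
\[
 0\to\mathrm{St}\to C_{\rho-1}(\Delta)\to\dots\to C_0(\Delta)\to\Z\to0,
\]
which stays exact after tensoring with~$M$. Dimension shifting now yields
$H_j(\Gamma;M)\cong H_{j-\rho}(\Gamma;M\otimes_\Z\mathrm{St})$, and this is zero for
$j<\rho$.
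\end{proof}

Theorem~\ref{thm:arith} follows by combining Theorem~\ref{thm:building} with
Theorem~\ref{thm:depth}.

\section{Lattices}\label{sec:lattices}

It remains to find quadratic extensions over which the rank is large.

\subsection{Choosing the quadratic extension}

We use the following published results. We refer to Tits~\cite{Tits} for indices of
semisimple groups and their distinguished vertices.
\begin{itemize}
\item A connected semisimple group over a number field is quasi-split at all but
  finitely many places~\cite[Theorem~6.7]{PR}.
\item (Kneser) A simply connected semisimple group over a $p$-adic field has trivial
  first Galois cohomology~\cite[Theorem~6.4]{PR}.
\item (Harder) A projective homogeneous variety of a connected linear algebraic group
  over a number field has a rational point if it has a point over every
  completion~\cite[Satz~4.3.3]{Har}; see also~\cite{Bvi}.
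\end{itemize}

\begin{lem}\label{lem:hasse}
Let $v_0\in S$ and let $\cP$ be a $k$-variety of parabolic subgroups of~$\bG$ of a
fixed type. Suppose that $\cP(k_{v_0})\ne\emptyset$ and that, for every place~$v$, the
variety~$\cP$ has a point over an extension of~$k_v$ of degree at most~$2$. Then
$\cP(L)\ne\emptyset$ for some quadratic field extension~$L/k$ in which $v_0$ splits.
\end{lem}
\begin{proof}
The set~$V$ of places with $\cP(k_v)=\emptyset$ is finite, because $\bG$ is
quasi-split almost everywhere, and $v_0\notin V$. For $v\in V$, choose
$a_v\in k_v^\times$ with $\cP(k_v(\sqrt{a_v}))\ne\emptyset$. Square classes are open.
So, by weak approximation, there is an $a\in k^\times$ that lies in the square class
of~$a_v$ for all $v\in V$, is a square at~$v_0$, and is a non-square at one further
finite place. Then $L=k(\sqrt a)$ is a field, $v_0$ splits in~$L$, and $\cP$ has
points over all completions of~$L$. Harder's theorem gives $\cP(L)\ne\emptyset$.
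\end{proof}

\begin{prop}\label{prop:rank}
Let $\bG$ be absolutely almost simple, let $v_0\in S$, and let $r=\rk_{k_{v_0}}\bG$.
\begin{enumerate}
\item If $\bG$ has type $B_\ell$, $C_\ell$, $E_7$, $E_8$, $F_4$, or~$G_2$, then
  $\rho(\bG,S)\ge r$.
\item If $\bG$ has type~$D_\ell$ with $\ell\ge5$, then $\rho(\bG,S)$ is at least the
  number of vertices among $1,\dots,\ell-2$ that are distinguished over~$k_{v_0}$.
  This number is at least $r-2$.
\item If $\bG$ is the special unitary group of a non-degenerate hermitian form over a
  quadratic field extension~$k'/k$, then $\rho(\bG,S)\ge r$.
\end{enumerate}
\end{prop}

\begin{proof}
In cases (i) and~(ii), let $\Theta$ be the set of vertices of the Dynkin diagram that
are distinguished over~$k_{v_0}$, omitting the vertices $\ell-1$ and~$\ell$ in
case~(ii). All diagram automorphisms fix $\Theta$ pointwise. Hence the variety~$\cP$
of parabolic subgroups with marked vertices~$\Theta$ is defined over~$k$. It has a
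point over a field~$K\supset k$ if and only if all vertices in~$\Theta$ are
distinguished over~$K$, and then $\rk_K\bG\ge\#\Theta$. We have $\#\Theta=r$ in
case~(i) and $\#\Theta\ge r-2$ in case~(ii).

So it suffices to verify the local hypothesis of Lemma~\ref{lem:hasse}. It is clear at
archimedean places. Let $v$ be finite and let $K/k_v$ be a quadratic field extension.
Restriction to~$K$ kills the $2$-torsion in the Brauer group of~$k_v$.

(i) We may replace $\bG$ by its adjoint group. It is an inner form of the split
adjoint group~$\bG_0$, whose fundamental group~$\mu$ is trivial or~$\mu_2$. The image
of the class of~$\bG$ in $H^2(K,\mu)$ is restricted from~$k_v$ and hence trivial. By
Kneser's theorem, the map $H^1(K,\bG_0)\to H^2(K,\mu)$ has trivial kernel. Thus $\bG$
splits over~$K$.

(ii) The group~$\bG$ is isogenous to the special orthogonal group of a central simple
algebra of degree~$2\ell$ with an orthogonal involution~\cite{Tits}. This algebra has
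exponent at most~$2$ and hence splits over~$K$. So $\bG_K$ is isogenous to the special
orthogonal group of a quadratic form of dimension~$2\ell$. Quadratic forms of
dimension at least~$5$ over~$K$ are isotropic, so the Witt index is at least $\ell-2$.
Hence the vertices $1,\dots,\ell-2$ are distinguished over~$K$.

(iii) The group~$\bG$ splits over~$k'$. If $v_0$ splits in~$k'$, we take $L=k'$.
Otherwise $r$ is the Witt index of the form at~$v_0$, and we let $\cP$ be the variety
of flags of totally isotropic subspaces of dimensions $1,\dots,r$. It has a point over
every completion of~$k'$, so Lemma~\ref{lem:hasse} gives an admissible field~$L$ with
$\rk_L\bG\ge r$.
\end{proof}

\subsection{Real and $p$-adic groups}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
By the Margulis arithmeticity theorem~\cite[Chapter~IX]{Mar}, there are a number
field~$k$, an absolutely simple $k$-group~$\bG$, and an archimedean place~$v_0$ such
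that $\mathrm{Ad}\,G\cong\bG(k_{v_0})^\circ$ and $\mathrm{Ad}\,\Gamma$ is commensurable
with~$\bG(\cO_k)$. Thus $\Gamma$ is $S$-arithmetic of type~$\bG$, where $S$ is the set
of archimedean places, and $\rk_{k_{v_0}}\bG=r$. For $\mathfrak{so}(p,q)$ with
$p+q=2\ell$ and $p\ge q+4$, the distinguished vertices are $1,\dots,q$, and
$q\le\ell-2$. So Proposition~\ref{prop:rank} gives $\rho(\bG,S)\ge r$ for all groups in
the two items, and $\rho(\bG,S)\ge r-2$ for the remaining groups of type~$D_\ell$.

In a lattice in a centre-free simple Lie group of rank at least~$2$, every sequence of
finite index subgroups with index tending to infinity is
Farber~\cite{ABB}, \cite[Theorem~10]{AGN}. We apply this to the
subgroups~$\mathrm{Ad}\,\Gamma_i$ of~$\mathrm{Ad}\,\Gamma$. The equivariant map
$\Gamma/\Gamma_i\to\mathrm{Ad}\,\Gamma/\mathrm{Ad}\,\Gamma_i$ has fibres of constant
size, and the kernel of~$\mathrm{Ad}$ is finite. Hence the proportion of points
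of~$\Gamma/\Gamma_i$ fixed by any given element of infinite order tends to zero. This
implies $\omega_\Sigma(\Gamma/\Gamma_i)\to0$, and Theorem~\ref{thm:arith}~(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
By the arithmeticity theorem, $\Gamma$ is $S$-arithmetic of a type~$\bG$ that becomes
isogenous to~$\bH$ at a place $v_0\in S$ with $k_{v_0}\cong K$.
Proposition~\ref{prop:rank} and Theorem~\ref{thm:arith} prove the claims for~$n<r$.

Lattices in~$\bH(K)$ are cocompact, so $\Gamma$ acts freely and cocompactly on the
Bruhat--Tits building, which is contractible and of dimension~$r$. Hence the homology
vanishes for $n>r$, and $H_r(\Gamma;\Z[Y_i])$ is free abelian. The remaining limit
follows from the identity $\sum_{n=0}^r(-1)^nb_n(Y_i;F)=\chi(\Gamma)$.
\end{proof}

\subsection{Examples}

\begin{ex}[explicit cocompact lattices]
Let $k=\Q(\sqrt2)$ and $L=\Q(\sqrt[4]2)$. The place at which $\sqrt2>0$ splits in~$L$.
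For $p\ge q\ge2$, the form
\[
 x_1^2+\dots+x_p^2-\sqrt2\,(y_1^2+\dots+y_q^2)
\]
defines a cocompact lattice in~$\mathrm{SO}(p,q)$ and has Witt index~$q$ over~$L$. The
hermitian form $\sum_{s=1}^dx_s\bar x_s$ for~$L/k$ defines a cocompact lattice
in~$\SL_d(\R)$, and its special unitary group splits over~$L$. So
Theorem~\ref{thm:arith} applies to these lattices for $n\le q-1$ and $n\le d-2$,
respectively.
\end{ex}

\begin{ex}[two places]
If $\bG$ is split of rank~$\ell$ and $\#S\ge2$, then $\rho(\bG,S)\ge2\ell$. Hence
$\SL_d(\Z[\sqrt2])$ and $\SL_d(\Z[1/p])$ have vanishing homology growth along Farber
sequences for all $n<2(d-1)$. This is the rank of the ambient group and twice the
rational rank. The range in Theorem~\ref{thm:arith} cannot be enlarged in general: the
group $\SL_2(\Z[1/p])$ has virtual cohomological dimension~$2$ and Euler characteristic
$(p-1)/12$, so its Betti number growth in degree~$2$ is positive.
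\end{ex}

\begin{ex}[congruence subgroups]
Let $\Gamma\le\mathrm{GL}_d(\Z)$ and $n$ be as in Theorem~\ref{thm:arith}, and let
$\Gamma(N)$ be the kernel of reduction modulo~$N$. If $t\in\Sigma$ has order~$j$
modulo~$N$, then $t^j-1$ is a non-zero matrix divisible by~$N$ whose entries are at
most exponential in~$j$. Thus $\omega_\Sigma(\Gamma/\Gamma(N))=O(1/\log N)$.
Uniformly in the field~$F$, we obtain
\[
 b_n\bigl(\Gamma/\Gamma(N);F\bigr)=O\Bigl(\frac1{\log N}\Bigr),
 \qquad
 t_n\bigl(\Gamma/\Gamma(N)\bigr)=O\Bigl(\frac{\log\log N}{\log N}\Bigr).
\]
\end{ex}

\end{document}
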